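\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[round]{natbib}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Asymptotic normality of the log-concave maximum likelihood estimator in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We find the pointwise limit distribution of the log-concave maximum likelihood estimator on $\R^4$. Four is the critical dimension, at which the entropy integral for convex functions first diverges. Where the log-density is smooth with non-singular Hessian, the error is of exact order $(n\log n)^{-1/4}$, and it is asymptotically normal with mean zero and an explicit variance. This order is smaller than the local minimax rate $n^{-1/4}$. In fact, the estimator is asymptotically equivalent to a kernel estimator, whose fourth-order kernel and local bandwidth matrix we identify. As applications, we construct asymptotically exact confidence intervals, obtain the same limit for the smoothed log-concave estimator of a strongly log-concave density, and compute the exact asymptotic bias of plug-in estimates of linear functionals.
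\end{abstract}

\section{Introduction}

The log-concave maximum likelihood estimator $\hat f_n$ has no bandwidth, yet it smooths the data. It is natural to ask how much smoothing it performs, and what its error at a point looks like. In one dimension the error is of order $n^{-2/5}$, and its limit is a non-linear functional of Brownian motion \citep{BRW2009}. We know of no published limit distribution in any dimension $d\geq2$. The same is true of the smoothed version of $\hat f_n$ studied by \citet{CS2013}, who established consistency for it and for its plug-in functionals.

This paper settles the case $d=4$. Bounded Lipschitz convex functions on a ball in $\R^d$ have $\epsilon$-entropy of order $\epsilon^{-d/2}$, so this is the dimension in which the entropy integral diverges logarithmically. The local minimax lower bound of \citet{SW2010} is $n^{-1/4}$, and chaining arguments suggest that maximum likelihood should miss this rate by a logarithmic factor. We prove instead that, at smooth points of positive curvature:
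\begin{enumerate}[(a)]
\setlength{\itemsep}{0pt}
\item the estimator \emph{gains} a logarithmic factor, its error being of order $(n\log n)^{-1/4}$;
\item the limit is a centred normal distribution, with a variance given in closed form;
\item the estimator is asymptotically linear in the data, with a fourth-order equivalent kernel.
\end{enumerate}
The reason is that the estimator uses its curvature to fit noise on logarithmically many small scales. Bending on a larger scale reduces the likelihood gained in this way, and so the small-scale fitting acts as a roughness penalty.

The main theorem is stated in Section~\ref{Sec:Limit}. In Section~\ref{Sec:Stiff} we determine the strength of the implicit penalty and outline the argument. Section~\ref{Sec:CI} gives confidence intervals, and Section~\ref{Sec:Appl} treats the smoothed estimator and functional estimation. The proofs are in the Appendix.

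Univariate limit theory under convexity constraints originates with \citet{GJW2001}; see also \citet{DR2009} for uniform rates and \citet{DHS2023} for confidence intervals. The multivariate estimator was introduced by \citet{CSS2010}, and shown to be consistent by \citet{CuleS2010} and \citet{DSS2011}. Its global risk is studied by \citet{KS2016}, \citet{KDR2019} and \citet{FGKS2021}, and that of convex least squares by \citet{KGGS2024}. Our methods owe more to other areas. Critical logarithms are familiar from optimal matching in the plane \citep{AKT1984,AST2019}, and the duality between Hessian constraints and martingale couplings is discussed by \citet{BB2025}. The comparison of primal and dual local energies is modelled on stochastic homogenisation \citep{AS2016}. An effective coefficient that grows like the square root of a logarithm, through a recursion over scales, appears in the work of \citet{ABK2024} on superdiffusion.

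\section{The log-concave maximum likelihood estimator on $\R^4$}

\subsection{Definition and basic properties}
\label{Sec:Def}

Let $X_1,X_2,\ldots$ be independent, with distribution $P_0$ and log-concave density $f_0=e^{-\psi_0}$ on $\R^4$. Let $\PP_n$ be the empirical distribution of the first $n\geq5$ observations, and $C_n$ their convex hull. The likelihood has a unique maximiser $\hat f_n=e^{-\hat\psi_n}$ among upper semi-continuous log-concave densities, and we write $\hat P_n$ for the corresponding distribution.

We use the following properties \citep{CSS2010,DSS2011}. The estimator is affine equivariant. The function $\hat\psi_n$ is a maximum of finitely many affine functions on $C_n$, is infinite elsewhere, and minimises $\int\psi\,d\PP_n+\int e^{-\psi}$ over convex $\psi$. Finally, $\int g\,d(\PP_n-\hat P_n)\geq0$ for convex $g$, with equality when $g=\hat\psi_n$.

By the theorem of \citet{Strassen1965}, the last property implies that, given the data, there are $Y_0\sim\hat P_n$ and $Y_1\sim\PP_n$ with $\E(Y_1|Y_0)=Y_0$. Taylor's formula with integral remainder, applied to $g(Y_1)-g(Y_0)$, then yields a finite measure $\mathsf M_n$ on $C_n$, with values in the non-negative definite matrices, such that
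\begin{equation}
\label{Eq:Mn}
\int g\,d(\PP_n-\hat P_n)=\int D^2g:d\mathsf M_n\qquad\text{for all }g\in C^2(\R^4).
\end{equation}
Here $X:Y=\tr(XY)$ for symmetric matrices $X,Y$.

We call $x$ \emph{regular} if, on a neighbourhood of $x$, the function $\psi_0$ is finite and has a positive definite Hessian $\cH=D^2\psi_0$ that is H\"older continuous with some positive exponent. Let $\mathcal R$ be the open set of regular points. Away from $\mathcal R$, nothing is assumed beyond log-concavity.

\subsection{Pointwise limit theory}
\label{Sec:Limit}

Let $G$ be the fundamental solution of $1+\frac34\Delta^2$ on $\R^4$. Its Fourier transform is
\[
\bigl(1+\tfrac34|\xi|^4\bigr)^{-1}=\mathrm{Re}\,\bigl(1+i\tfrac{\sqrt3}{2}|\xi|^2\bigr)^{-1},
\]
so $G$ is the real part of a Bessel kernel. It is radial, decays exponentially, and is smooth apart from a logarithmic singularity at the origin. It integrates to one and its moments of orders one to three vanish. By Plancherel's theorem, $\nabla G\in L^2$ and
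\[
\sigma^2\equiv\int G^2=\frac{1}{8\pi^2}\int_0^\infty\frac{k^3\,dk}{(1+\frac34k^4)^2}=\frac1{24\pi^2}.
\]
For $x\in\mathcal R$, define a bandwidth matrix and the associated kernel estimator by
\[
B_n(x)=\biggl[\frac{\{\det\cH(x)\}^{1/2}\log n}{192\pi^2f_0(x)\,n}\biggr]^{1/8}\cH(x)^{-1/2},\qquad
\bar f_n(x)=\sum_{i=1}^n\frac{G\bigl(B_n(x)^{-1}(X_i-x)\bigr)}{n\det B_n(x)}.
\]

\begin{thm}
\label{Thm:Main}
Let $f_0$ be a log-concave density on $\R^4$.
\begin{description}
\item[(a)] For every compact $\mathcal K\subseteq\mathcal R$ and every $\delta>0$,
\[
\sup_{x\in\mathcal K}\PP\bigl\{(n\log n)^{1/4}|\hat f_n(x)-\bar f_n(x)|>\delta\bigr\}\to0.
\]
\item[(b)] For every $x\in\mathcal R$,
\[
(n\log n)^{1/4}\{\hat f_n(x)-f_0(x)\}\stackrel{d}{\to}N\bigl(0,\tau^2(x)\bigr),\qquad
\tau^2(x)=\frac{f_0(x)^{3/2}\{\det\cH(x)\}^{1/4}}{\sqrt3\,\pi}.
\]
At finitely many distinct regular points, the convergence is joint and the limits are independent.
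\end{description}
\end{thm}

There is no conflict with the lower bound of \citet{SW2010}. Their least favourable perturbations change the Hessian by an amount of order one on a shrinking ball, so they leave every bounded H\"older class. The theorem shows that in four dimensions $\hat f_n$ benefits from smoothness beyond the second derivative, although the constraint refers only to the second derivative.

\subsection{The implicit roughness penalty}
\label{Sec:Stiff}

The constants in Theorem~\ref{Thm:Main} come from a periodic problem. Let $\Pi$ be a Poisson process of intensity $m$ on the torus $\T=\R^4/L\mathbb Z^4$, let $W=m^{-1/2}(\Pi-m\,dx)$, and write $\ip Wv=\int v\,dW$. For $\epsilon>0$, put
\begin{equation}
\label{Eq:Periodic}
E(m,L,\epsilon)=L^{-4}\,\E\max_z\Bigl\{-\ip Wz-\frac\epsilon2\int_\T z^2\Bigr\},
\end{equation}
where the maximum is over periodic $z$ for which $z(x)+|x|^2/2$ is convex. Define
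\[
\gamma(\nu)=\tfrac14E(\nu,\log^{10}\nu,1).
\]

\begin{thm}
\label{Thm:Stiff}
As $\nu\to\infty$, we have $\gamma(\nu)^2/\log\nu\to1/(96\pi^2)$.
\end{thm}

Here is an informal account of the two theorems. A Poisson process is invariant under linear maps of determinant one. Hence a convex function whose Hessian is locally $I+D^2u$ on average can gain about $4\gamma\det(I+D^2u)^{1/4}$ per unit volume by fitting small-scale noise. Expanded to second order, this amounts to a penalty $\frac38\gamma\int(\Delta u)^2$. In suitable units, the error $u$ of the estimated convex function should therefore satisfy
\begin{equation}
\label{Eq:PDE}
\gamma\bigl(u+\tfrac34\Delta^2u\bigr)=-W.
\end{equation}
This equation determines the derivative of \eqref{Eq:Periodic} in $\epsilon$, which gives $d\gamma^2/d\log\nu=\sigma^2/4$.

The difficulty is one of precision. The total gain is of order $\gamma$, whereas the part that determines $u$ is of order $1/\gamma$. Cutting space into boxes already produces errors of the latter size. We therefore use such comparisons only for a priori bounds. To derive \eqref{Eq:PDE}, we shear the data and the fitted function together inside small cubes. This preserves the distribution of the sample, and the unknown errors cancel outside thin layers around the faces of the cubes.

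\section{Confidence intervals}
\label{Sec:CI}

Since $\hat\psi_n$ converges faster than $n^{-1/4}$, its second differences at spacing $n^{-1/8}$ estimate $\cH$. With $e_1,\ldots,e_4$ the standard basis, let
\[
\hat\cH_{jk}(x)=\frac{n^{1/4}}4\sum_{a,b\in\{-1,1\}}ab\,\hat\psi_n\bigl(x+n^{-1/8}(ae_j+be_k)\bigr).
\]
Define $\hat\tau(x)$ by substituting $\hat f_n$ and $\hat\cH$ into the formula for $\tau(x)$, setting $\hat\tau(x)=0$ if the result is undefined.

\begin{cor}
\label{Cor:CI}
Let $x\in\mathcal R$ and $\alpha\in(0,1)$, and let $z_{\alpha/2}$ be the upper $\alpha/2$ point of $N(0,1)$. The interval with endpoints $\hat f_n(x)\pm z_{\alpha/2}\hat\tau(x)(n\log n)^{-1/4}$ contains $f_0(x)$ with probability tending to $1-\alpha$.
\end{cor}

The interval is computed from $\hat f_n$ alone and needs no bias correction. However, the error bounds in our proofs decay very slowly, and we make no claim about its coverage at moderate sample sizes.

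\section{Other applications}
\label{Sec:Appl}

\subsection{The smoothed estimator}

Let $\hat A$ be the sample covariance matrix minus the covariance matrix of $\hat f_n$. The estimator of \citet{CS2013} is the convolution $\tilde f_n$ of $\hat f_n$ with $N_4(0,\hat A)$.

\begin{cor}
\label{Cor:Smooth}
Suppose that $\psi_0(x)-a|x|^2$ is convex for some $a>0$. Then Theorem~\ref{Thm:Main}(b) holds with $\tilde f_n$ in place of $\hat f_n$.
\end{cor}

For these densities, then, smoothing has no first-order effect on the pointwise error.

\subsection{Functional estimation problems}

By \eqref{Eq:Mn}, the measure $\mathsf M_n$ describes the difference between plug-in and empirical estimates of linear functionals. It obeys a law of large numbers, with limiting density
\[
\mathsf m=\frac{f_0^{1/2}(\det\cH)^{1/4}}{8\sqrt3\,\pi}\,\cH^{-1}.
\]

\begin{thm}
\label{Thm:Bias}
If $F$ is a continuous symmetric matrix field with compact support in $\mathcal R$, then $(n/\log n)^{1/2}\int F:d\mathsf M_n\stackrel{p}{\to}\int F:\mathsf m$. In particular, if $g\in C^2$ has compact support in $\mathcal R$, then
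\[
\Bigl(\frac n{\log n}\Bigr)^{1/2}\int g\,(\hat f_n-f_0)\stackrel{p}{\to}-\int D^2g:\mathsf m.
\]
\end{thm}

Since $\hat A\geq2\mathsf M_n(\R^4)$, this also bounds the amount of automatic smoothing from below. For standard normal data, for instance, $\tr\hat A\geq\{8/\sqrt3-o_p(1)\}(n^{-1}\log n)^{1/2}$.

\section{Appendix}

\subsection{Notation and standard facts}

Throughout, $\nu\to\infty$, $\lambda=\log\nu$ and $\gamma=\gamma(\nu)$. The letters $A,A_1,\ldots$ denote arbitrary fixed exponents. The positive constants $c,C$ never depend on these exponents, though they may depend on $f_0$ and on a compact subset of $\mathcal R$.

An event holds \emph{with high probability} (w.h.p.) if it fails with probability $O(\lambda^{-D})$ for every $D$. Adapting the notation of \citet{EKY2013}, we write $X\prec Y$ if, for all $\kappa,D>0$, we have $X\leq\lambda^\kappa Y+\lambda^{-D}$ w.h.p. All such bounds are uniform in the deterministic parameters. They may therefore be intersected over $\lambda^A$ parameter values, and extended from a net when the quantities involved are $\lambda^A$-Lipschitz in the parameter. Errors of order $\nu^{-c}$ are called \emph{negligible}, and are usually suppressed.

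For a symmetric matrix $X$, let $|X|$ be its Frobenius norm, $X^\circ=X-\frac14(\tr X)I$ and $q(X)=|X|^2/(1+|X|)$. We use $q$ for scalars too. It is convex, $q(aX)\leq a^2q(X)$ for $a\geq1$, and splitting according to whether $|X|\leq1$ gives
\begin{equation}
\label{Eq:Huber}
\int|F||X|\leq2\|F\|_2\Bigl(\int q(X)\Bigr)^{1/2}+2\|F\|_\infty\int q(X).
\end{equation}
Let $\mathcal P$ be the set of symmetric matrices with determinant one and eigenvalues in $[1/2,2]$. If $I+X\geq0$ and $0<\theta\leq1/2$, then
\begin{equation}
\label{Eq:Algebra}
\min_{P\in\mathcal P}P:(I+X)\leq\tr(I+X)-\theta q(X^\circ)+C\theta^2q(X).
\end{equation}
To see this, take $P=e^{-\theta Z}\leq I-\theta Z+\theta^2|Z|^2I$, where $Z=X^\circ/(1+|X^\circ|)$.

We write $[\chi,v]=D^2(\chi v)-\chi D^2v$. This involves no second derivatives of $v$, and $\int\tr[\chi,v]=-\int\chi\Delta v$ for compactly supported $\chi$. Integrals against a matrix measure $M$ are written $\int M:F$.

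Fix a smooth radial probability density $\phi$ supported in the unit ball. Put $\phi_\rho=\rho^{-4}\phi(\cdot/\rho)$ and $v_\rho=v*\phi_\rho$, also when $v$ is a measure. By Newton's theorem, $\phi_1-\phi_2=\Delta K$ for a smooth radial $K$ supported in the ball of radius two. With $K_\rho=\rho^{-2}K(\cdot/\rho)$,
\begin{equation}
\label{Eq:Dyadic}
v_\rho-v_{2\rho}=K_\rho*\Delta v,\qquad\|K_\rho\|_2=\|K\|_2.
\end{equation}

The \emph{weight with centre $x_1$ and radius $R$} is $\omega(x)=\exp\{-(1+|x-x_1|^2/R^2)^{1/2}\}$, cut off smoothly between distances $\lambda^2R/2$ and $\lambda^2R$ from $x_1$. Up to errors $e^{-c\lambda^2}$, which will always be negligible, $|D^k\omega|\leq CR^{-k}\omega$ for $k\leq3$, and $\omega(x')\leq C\omega(x)$ for $|x-x'|\leq4R$.

We use four standard facts.
\begin{description}
\item[(F1)] If $D^2v\geq-2I$ on $B(x,\rho)$ and $\int_{B(x,\rho)}v^2\leq\rho^8$, then $|v(x)|\leq C\rho^2$ and $|\nabla v(x)|\leq C\rho$. This is the interior estimate for convex functions \citep[Section~6.3]{EG1992}.
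\item[(F2)] Let $\Pi$ be a Poisson process, or the counting measure of an independent and identically distributed sample. Suppose its intensity is at most $\bar m\in[\nu^c,\nu^C]$ on a ball or cube $B$ of diameter $R\in[1,\nu^C]$. Then the supremum of $|\int_Bv\,d(\Pi-\E\Pi)|$ over all $v$ with $|v|\leq R^2$, $|\nabla v|\leq R$ and $D^2v\geq-I$ is at most $C\bar m^{1/2}\lambda R^4$, except with probability $e^{-c\lambda^2}$. Its $L^p$ norms are of at most the same order. Given the number of points, this follows from the entropy bound $C\epsilon^{-2}$ of \citet{Bronshtein1976}, Dudley's inequality and the bounded differences inequality. Bernstein's inequality controls the number of points.
\item[(F3)] Let $Z$ be a function of independent variables, and let $Z_i'$ be its value when the $i$th variable is resampled. Let $\mathcal V$ be the conditional expectation of $\sum_i(Z-Z_i')_+^2$ given the original variables. If $|Z-Z_i'|\leq b$, then $\|Z-\E Z\|_p\leq C_p(\|\mathcal V^{1/2}\|_p+b)$ for $p\geq2$ \citep[Theorems~2 and~4]{BBLM2005}.
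\item[(F4)] Let $\Pi$ be as in (F2), with constant intensity $m\geq\nu$ on a cube $Q$ of side at most $\lambda^A$. The supremum of $|\int_Qv\,d(\Pi/m)-\int_Qv|$ over $\lambda^A$-Lipschitz $v$ with $|v|\leq\lambda^A$ is negligible in every $L^p$. For this, subdivide $Q$ into cubes of side about $\nu^{-1/10}$.
\end{description}

\subsection{The periodic problem}

The functions allowed in \eqref{Eq:Periodic} are $CL$-Lipschitz, so there is a unique maximiser $z$. Its law is translation invariant. The substitution $z\mapsto r^{-2}z(r\,\cdot)$ and the envelope theorem give
\begin{equation}
\label{Eq:Scaling}
E(m,L,\epsilon)=E(mr^4,L/r,\epsilon r^4),\qquad\partial_\epsilon E=-\tfrac12\E z(0)^2.
\end{equation}

\begin{lem}
\label{Lem:Dual}
Let $m\in[\nu,\nu^C]$, $L\in[\lambda,\nu^C]$ and $\epsilon\geq1$. There is a non-negative definite matrix measure $N$ on $\T$ such that $\ip{W+\epsilon z}v=\int N:D^2v$ for all $v\in C^2(\T)$, and
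\begin{equation}
\label{Eq:TorusBound}
\tr N(\T)+\epsilon\int_\T z^2=-\ip Wz\leq C\lambda L^4.
\end{equation}
The inequality holds except with probability $e^{-c\lambda^2}$, and also in each $L^p$ with $C$ depending on $p$. Moreover, $c\lambda^{1/2}\leq\gamma\leq C\lambda$.
\end{lem}

\begin{proof}
Put $\Lambda=W+\epsilon z$. Optimality gives $\ip\Lambda v\geq\ip\Lambda z$ for all admissible $v$, so $a=-\ip\Lambda z\geq0$. For a continuous symmetric matrix field $F$, let $p(F)$ be the least $t\geq0$ with $F\geq-tI$ everywhere. Then $p$ is sublinear and $-\ip\Lambda v\leq a\,p(D^2v)$. The Hahn--Banach and Riesz theorems give a measure $N$ with the stated representation property and with $-\int N:F\leq a\,p(F)$ for all $F$. Hence $N\geq0$ and $\tr N(\T)\leq a$. We choose $N$ measurably. As $\rho\to0$,
\begin{equation}
\label{Eq:Slack}
0\leq\int N:(I+D^2z_\rho)\to\tr N(\T)-a,
\end{equation}
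so $\tr N(\T)=a$. Constants may be added to $z$, so its mean value is $-W(\T)/(\epsilon L^4)$. Applying (F2) to $z$ minus its mean proves \eqref{Eq:TorusBound}. The maximum in \eqref{Eq:Periodic} equals $\tr N(\T)+\frac\epsilon2\int z^2$, so $\gamma\leq C\lambda$.

For the lower bound, take $(m,L,\epsilon)=(\nu,\lambda^{10},1)$. Let $k$ be the sum of the $K_\rho$ over dyadic $\rho\in[\nu^{-1/5},\nu^{-1/10}]$. Then $\Delta k$ is a difference of two mollifiers, and Plancherel's theorem gives $\|k\|_2^2\geq c\lambda$. Also, $\|k\|_\infty\leq C\nu^{2/5}$ and $\|k\|_1\leq C\nu^{-1/5}$. Thus $(k*W)(x)/\|k\|_2$ is asymptotically standard normal, and $k*z$ is negligible. So the set where $|k*\Lambda|\geq\lambda^{1/2}$ has expected volume at least $cL^4$. On the other hand,
\[
k*\Lambda=\sum_{i,j}\partial_i\partial_j\Delta^{-1}(\Delta k*N_{ij}).
\]
The operators $\partial_i\partial_j\Delta^{-1}$ are of weak type $(1,1)$ by the Calder\'on--Zygmund theorem, with a constant that does not depend on $L$, by scaling. The same volume is therefore at most $C\lambda^{-1/2}\tr N(\T)$. It follows that $4\gamma\geq L^{-4}\E\tr N(\T)\geq c\lambda^{1/2}$.
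\end{proof}

From now on,
\[
m=\nu\gamma,\qquad L=\lambda^{10}\gamma^{-1/4},\qquad\gamma_\epsilon=\tfrac14E(m,L,\epsilon),\qquad\BB=B(0,\lambda^5).
\]
By \eqref{Eq:Scaling}, $\gamma_\epsilon=\gamma$ when $\epsilon=\gamma$. We take $\Pi$ to be a Poisson process of intensity $m$ on $\R^4$, and $W=m^{-1/2}(\Pi-m\,dx)$.

Let $\epsilon\in[\gamma,\lambda^A]$, and let $P$ be symmetric with determinant one and eigenvalues in $[1/3,3]$. Restrict $\Pi$ to $P^{-1/2}[-L/2,L/2)^4$, regard this set as a torus, and solve \eqref{Eq:Periodic} there under the constraint $D^2z\geq-P$. Call the maximiser $z^P$ and its dual measure $N^P$. The map $x\mapsto P^{1/2}x$ transforms this into the problem with $P=I$. By \eqref{Eq:TorusBound} and (F1), w.h.p.
\begin{equation}
\label{Eq:zSup}
\|z^P\|_\infty\leq\lambda^C\epsilon^{-1/4}.
\end{equation}

The next lemma shows that $\epsilon z^P$ is no larger than white noise. For a function $\chi$, put $\chi^{[\rho]}(x)=\rho^{-2}\|\chi\|_{L^2(B(x,3\rho))}$. Note that $\|\chi^{[\rho]}\|_p\leq C\|\chi\|_p$ for $p=2,\infty$.

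\begin{lem}
\label{Lem:Noise}
Let $\Xi$ be $W$ or $\epsilon z^P$. Let $g$ and $\chi$ be deterministic functions on the torus with $\|g\|_\infty,\|\chi\|_{C^2}\leq\lambda^A$, and let $R\in[\lambda^{-A},\lambda]$.
\begin{description}
\item[(a)] $|\ip\Xi g|\prec\|g\|_2$.
\item[(b)] Simultaneously for all smooth $v$ with $\|v\|_{C^3}\leq\lambda^A$,
\[
|\ip\Xi{\chi v_R}|\prec R^{-2}\int\chi^{[R]}|v|,\qquad
|\ip\Xi{\chi(v-v_R)}|\prec\sup_{\rho\leq R}\int\chi^{[\rho]}|\Delta v|.
\]
When $\Xi=\epsilon z^P$, it suffices that $\|v\|_{C^1}\leq\lambda^A$.
\item[(c)] $|\gamma_\epsilon-\gamma|\prec1$.
\end{description}
\end{lem}

\begin{proof}
\textbf{(a)} For $W$ this is Bernstein's inequality. In the other case we may take $P=I$ and $\|g\|_2=1$, and we condition on the number of points. For $j=0,1$, let $V_j$ and $z_j$ be the maximum and the maximiser when $W$ is replaced by $W+jg$.

If $z,z'$ are the maximisers for two noises $W,W'$, then adding their optimality conditions gives $\epsilon\|z-z'\|_2^2\leq\ip{W'-W}{z-z'}$. This has two consequences. First, $\delta=\epsilon(z_1-z_0)$ satisfies $\|\delta\|_2\leq1$. Hence $Z=\epsilon(V_0-V_1)$, which lies between $\ip{\epsilon z_1}g$ and $\ip{\epsilon z_0}g$, is within distance one of the latter. Second, moving one point changes $z_j$ negligibly in $L^2$. The change is then also negligible in supremum norm, by the Lipschitz bound.

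Moving a point from $x$ to $x'$ therefore changes $V_j$ by $m^{-1/2}\{z_j(x)-z_j(x')+O(\nu^{-c})\}$. So it changes $Z$ by at most $m^{-1/2}\{|\delta(x)|+|\delta(x')|+\nu^{-c}\}$. By (F4), the quantity $\mathcal V$ in (F3) is bounded in every $L^p$, and hence so is $Z$ minus its conditional mean. Finally, the conditional mean of $\epsilon z_0(x)$ does not depend on $x$, so it equals $-W(\T)/L^4$. Its integral against $g$ is at most $|W(\T)|/L^2\prec1$ in absolute value.

\textbf{(b)} By (a) and a net, $|\phi_R*(\chi\Xi)|\prec R^{-2}\chi^{[R]}$ and $|K_\rho*(\chi\Xi)|\prec\chi^{[\rho]}$ everywhere, for $\rho\geq\lambda^{-A_1}$. The first bound gives the first claim. For the second, use \eqref{Eq:Dyadic} to write $v-v_R$ as a sum of $O(\log\lambda)$ terms $K_\rho*\Delta v$ and a remainder $v-v_{\rho_0}$, where $\rho_0$ is of order $\lambda^{-A_1}$. For large $A_1$ the remainder contributes at most $\lambda^{-D}$. This follows from (F2) when $\Xi=W$, and from \eqref{Eq:zSup} otherwise.

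\textbf{(c)} Since $\Delta z\geq-4$ and $\int_\T\Delta z=0$, we have $\int_\T|\Delta z|\leq8L^4$. Apply (b) with $\chi=1$, $R=1$ and $v$ a fine mollification of $z$. This gives $\epsilon\|z\|_2^2\prec L^2\|z\|_2+L^4$, and so $\epsilon\|z\|_2^2\prec L^4$. With the moment bounds in Lemma~\ref{Lem:Dual}, we obtain $\epsilon\E z(0)^2\prec1$. Now integrate the derivative in \eqref{Eq:Scaling} from $\gamma$ to $\epsilon$.
\end{proof}

To make all derivatives classical, we henceforth mollify every maximiser so finely that it changes by at most $e^{-\nu}$, and leave its dual measure unchanged. This has a negligible effect.

A smooth function $u$ and a non-negative definite matrix measure $M$ on $\BB$ form a \emph{local solution with parameters} $(P,\epsilon)$ if the following hold w.h.p.:
\begin{description}
\setlength{\itemsep}{0pt}
\item[(S1)] $P+D^2u\geq0$ and $\int_\BB M:(P+D^2u)\leq\nu^{-c}$;
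\item[(S2)] $|\int M:D^2v-\ip{W+\epsilon u}v|\leq\nu^{-c}$ for all $v\in C_c^\infty(\BB)$ with $D^2v\geq-I$;
\item[(S3)] $\|u\|_{C^1(\BB)}+\tr M(\BB)\leq\lambda^C$.
\end{description}
By linearity, (S2) also holds for $v=\chi\Psi$, where $\Psi$ is smooth and convex, $\chi$ is smooth and supported in $\frac23\BB$, and $\|\chi\|_{C^2},\|\Psi\|_{C^1}\leq\lambda^A$. Indeed, $\chi$ is a difference of two non-negative cut-offs, and each resulting product has Hessian at least $-\lambda^{O(1)}I$. By Lemma~\ref{Lem:Dual} and \eqref{Eq:Slack}, $(z^P,N^P)$ is a local solution with parameters $(P,\epsilon)$.

\begin{lem}
\label{Lem:Local}
Let $(u,M)$ be $(z^P,N^P)$, or a local solution with parameters $(I,\gamma)$. The following holds w.h.p. Let $\Psi_1,\Psi_2$ be any smooth convex functions on $\frac34\BB$ with $\|\Psi_i\|_{C^1}\leq\lambda^C$, such that $y=\Psi_1-\Psi_2$ satisfies $|y|\leq\eta\leq\lambda^C$. Then, for all $\chi\in C_c^\infty(\frac12\BB)$ and a larger constant $C$,
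\[
\int_{\frac12\BB}M:D^2\Psi_1\leq\lambda^C,\qquad\Bigl|\int M:[\chi,y]\Bigr|\leq\lambda^C\eta^{1/2}\|\chi\|_{C^2}.
\]
\end{lem}

\begin{proof}
Let $\chi_1\geq0$ be a cut-off that equals one on $\frac12\BB$ and is supported in $\frac23\BB$. Then $|\ip{W+\epsilon u}{\chi_1\Psi_1}|\leq\lambda^C$. Here we use (F2) for $W$, Lemma~\ref{Lem:Noise}(b) for $\epsilon z^P$, and (S3) for $\gamma u$. Since $|\int M:[\chi_1,\Psi_1]|\leq\lambda^C$ by (S3), the first claim follows from (S2).

Next, $\Psi=\Psi_1+\Psi_2+y^2/(2\eta)$ has $C^1$ norm at most $\lambda^C$, and
\[
D^2\Psi=(1+y/\eta)D^2\Psi_1+(1-y/\eta)D^2\Psi_2+\eta^{-1}\nabla y\nabla y^T\geq\eta^{-1}\nabla y\nabla y^T.
\]
The first claim, applied to $\Psi$, gives $\int_{\frac12\BB}M:\nabla y\nabla y^T\leq\lambda^C\eta$. The second claim follows from the Cauchy--Schwarz inequality and (S3).
\end{proof}

\begin{lem}
\label{Lem:Ref}
Let $P\in\mathcal P$ and $0\leq\chi\in C_c^\infty(\frac12\BB)$ be deterministic, and put $e=\lambda^C\epsilon^{-1/16}\|\chi\|_{C^2}$. Then w.h.p.
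\[
-\ip W{\chi z^P}\geq4\gamma_\epsilon\int\chi-e,\qquad\int\chi\,dN^P\leq\Bigl(\gamma_\epsilon\int\chi+e\Bigr)P^{-1}.
\]
\end{lem}

\begin{proof}
We may assume $\|\chi\|_{C^2}=1$. Let $e_1$ denote any bound of the form $\lambda^C\epsilon^{-1/8}$, and put $j(v)=-\ip W{\chi v}-\frac\epsilon2\int\chi v^2$. Let $\mathcal Z_P$ be the set of smooth $v$ on $\BB$ that obey the bound \eqref{Eq:zSup} and satisfy $D^2v\geq-P$. For $v\in\mathcal Z_{P'}$, we use in turn concavity, (S2) with Lemma~\ref{Lem:Local}, and (S1):
\begin{align}
j(v)-j(z^P)&\leq-\ip{W+\epsilon z^P}{\chi(v-z^P)}\nonumber\\
&\leq-\int\chi N^P:D^2(v-z^P)+e_1\leq\int\chi N^P:(P'-P)+e_1.\label{Eq:Compare}
\end{align}
Taking $P'=P$ shows that w.h.p. $j(z^P)$ is within $e_1$ of $\sup_{\mathcal Z_P}j$. Adding, removing or moving a point changes this supremum by at most $m^{-1/2}\lambda^C\epsilon^{-1/4}$. By bounded differences and the concentration of the number of points in $\BB$, the supremum is within $e_1$ of its mean w.h.p. Both variables have second moments $\lambda^{O(1)}$, by (F2), so their means are also within $e_1$ of each other. Translation invariance on the torus gives $\E j(z^P)=4\gamma_\epsilon\int\chi$. Hence w.h.p.
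\begin{equation}
\label{Eq:j}
\Bigl|j(z^P)-4\gamma_\epsilon\int\chi\Bigr|\leq e_1.
\end{equation}
This holds for every $P$ for which $z^P$ was defined, and it implies the first claim.

Put $\hat N=P^{1/2}(\int\chi\,dN^P)P^{1/2}$ and $\theta=\epsilon^{-1/16}$. In \eqref{Eq:Compare}, take $P'=P^{1/2}e^{\pm\theta Z}P^{1/2}$ and $v=z^{P'}$, where $Z$ runs through an orthonormal basis of the traceless symmetric matrices. By \eqref{Eq:j}, $\hat N:(e^{\pm\theta Z}-I)\geq-e_1$. Therefore $|\hat N^\circ|\leq e_1/\theta+\lambda^C\theta$. Finally, (S1), (S2) and Lemma~\ref{Lem:Local} give
\[
\tr\hat N\leq-\ip{W+\epsilon z^P}{\chi z^P}+e_1\leq j(z^P)+e_1.
\]
Together with \eqref{Eq:j}, these bounds prove the second claim.
\end{proof}

\subsection{A priori estimates}

We treat two models together. The second is needed only for Theorem~\ref{Thm:Stiff}.

\emph{Model 1: maximum likelihood.} Fix a regular point. By affine equivariance, we may assume that it is the origin and that $\cH(0)=I$. Put
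\[
\nu=\{nf_0(0)(1-n^{-1/10})\}^{1/2},\qquad h=(\gamma/\nu)^{1/4},\qquad\text{so that}\quad m=\nu^2h^4,\quad m^{1/2}h^2=\gamma.
\]
The points $X_i/h$ have intensity $m_n(x)=nh^4f_0(hx)$, and $m\leq m_n\leq(1+2n^{-1/10})m$ on $\BB$. Let $W_n$ be $m^{-1/2}$ times their centred counting measure.

The law of $X_i/h$ is a mixture that gives weight $p=m|\BB|/n\leq\nu^{-c}$ to the uniform distribution on $\BB$. The number of points from this component is binomial, and can be coupled to equal a Poisson variable with the same mean except with probability $p$. We construct this component and $\Pi\cap\BB$ from one sequence of independent uniform points, independent of the two counts and of the rest of the sample. Then the two coincide except with probability $p$. The remaining observations have intensity at most $2n^{-1/10}m$ on $\BB$.

Let $\Psi=h^{-2}\hat\psi_n(h\,\cdot)$, extended to $\R^4$ as a maximum of affine functions and then mollified as above. Let $\Psi_0=h^{-2}\psi_0(h\,\cdot)$ and $\hat u=\Psi-\Psi_0$. Let $u$ be $\Psi$ minus the second-order Taylor polynomial of $\Psi_0$ at the origin. Then $I+D^2u=D^2\Psi$, and $u-\hat u$ is negligible in $C^2(\BB)$ by H\"older continuity of $\cH$.

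Let $\Lambda$ be the image of $m^{-1/2}n(\PP_n-\hat P_n)$ under $x\mapsto x/h$. Rescaling $\mathsf M_n$ gives a measure $M$ with $\ip\Lambda v=\int M:D^2v$, and $\int M:D^2\Psi$ is negligible. On $C_n/h$,
\begin{equation}
\label{Eq:Lambda}
\Lambda=W_n+m^{-1/2}m_n(1-e^{-h^2\hat u})\,dx.
\end{equation}
Let $V$ be the maximum over convex $\psi$ of the objective
\[
J(\psi)=-\gamma^{-1}\Bigl\{\sum_{i=1}^n(\psi-\psi_0)(X_i)+n\int e^{-\psi}\Bigr\}.
\]
Finally, let $R_0=c/h$, with $c$ so small that $I/2\leq D^2\Psi_0\leq2I$ and $m/2\leq m_n\leq2m$ on $B(0,3R_0)$.

\emph{Model 2: a large torus.} Let $(u,M)$ be the maximiser and dual measure for \eqref{Eq:Periodic}, with $\epsilon=\gamma$, on a torus of side $L'\in[\nu^{1/10},\nu]$. The data are the points of $\Pi$ in $[-L'/2,L'/2)^4$. Let $J$ be the objective and $V$ its maximum, and put $\hat u=u$, $\Lambda=W+\gamma u$ and $R_0=L'/6$.

\begin{lem}
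\label{Lem:Crude}
In both models, w.h.p., for all $x\in B(0,R_0/2)$,
\[
|\hat u(x)|\leq C\lambda^{1/4},\qquad|\nabla\hat u(x)|\leq C\lambda^{1/8},\qquad\tr M(B(x,1))\leq\lambda^C.
\]
In Model 2 the failure probability is at most $e^{-c\lambda^2}$. In both models, $(u,M)$ is a local solution with parameters $(I,\gamma)$.
\end{lem}

\begin{proof}
We first claim that $\tr M$ has total mass at most $\nu^C$, and that
\begin{equation}
\label{Eq:Amp}
|\hat u|\leq a^2,\qquad|\nabla\hat u|\leq a
\end{equation}
on $B(0,R_0)$, with $a=\nu^{-c}R_0$. In Model 2 this follows from \eqref{Eq:TorusBound} and (F1).

In Model 1 the total mass is $\ip\Lambda{|x|^2/2}$, and Markov's inequality bounds it. The expected squared Hellinger distance between $\hat f_n$ and $f_0$ is $O(n^{-2/5}\log n)$ \citep[Theorem~1]{KDR2019}, so w.h.p. this distance is negligible. Hellinger convergence of log-concave densities implies convergence almost everywhere \citep[Proposition~2]{CuleS2010}. By convexity, it then implies locally uniform convergence of their logarithms in the interior of the limiting support. Thus $|\hat\psi_n-\psi_0|\leq1$ on $B(0,2hR_0)$, and the $L^2$ norm of $\hat\psi_n-\psi_0$ on this ball is negligible. Now (F1) gives \eqref{Eq:Amp}.

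Suppose that \eqref{Eq:Amp} holds on some ball, with $a\geq C_1\lambda^{1/8}$. Let $\omega$ be a weight of radius $R=C_0a$ supported in that ball. If $C_0$ is large, then
\[
\ip\Lambda{\omega\hat u}=\int\omega M:D^2\hat u+\int M:[\omega,\hat u]\leq-\frac14\int\omega\tr M.
\]
On the other hand, $\ip\Lambda{\omega\hat u}\geq c\gamma\int\omega\hat u^2-C\lambda R^4$. This follows from \eqref{Eq:Lambda} and from (F2), applied to the pieces of $\omega\hat u$ in a partition of unity at scale $R$. Hence
\[
\gamma\int\omega\hat u^2+\int\omega\tr M\leq C\lambda a^4.
\]
Since $\gamma\geq c\lambda^{1/2}$, (F1) gives \eqref{Eq:Amp} near the centre of $\omega$, with $a$ replaced by $C(\lambda^{1/8}a)^{1/2}$. This is at most $a/2$ if $C_1$ is large.

So we may halve $a$ at the cost of reducing the radius of the ball by $C\lambda^2a$. We repeat this until $a$ is of order $\lambda^{1/8}$. The total loss of radius is $o(R_0)$, and only $\nu^C$ applications of (F2) are needed. This proves the displayed bounds, and hence (S3). Property (S1) has already been noted. In Model 1, (S2) follows from \eqref{Eq:Lambda} and from (F2), applied to the observations that are not in $\Pi$.
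\end{proof}

From now on $(u,M)$ comes from either model, and $H=I+D^2u$. Given $A$, we choose
\begin{equation}
\label{Eq:Scales}
r=\lambda^{-A_1},\qquad r_1=\lambda^{-A_2},\qquad\epsilon=\lambda^{A_3},\qquad r_2=\lambda^{-A_4},
\end{equation}
where each exponent is sufficiently large in terms of $A$ and the preceding ones. We write $\approx$ and $\lessapprox$ for relations that hold w.h.p. up to an error $O(\lambda^{-100})$. Put
\[
y=u-u_r,\qquad H_r=I+D^2u_r,\qquad\bar M=M_{r_1}+r_1I.
\]
Then $y$ is a difference of convex functions with $|y|\leq\lambda^Cr$, so Lemma~\ref{Lem:Local} applies to it. Also, $M$ may be replaced by $\bar M$ in its integral against any field supported in $\frac12\BB$ whose $C^1$ norm is at most $r^{-C}$.

\begin{prop}
\label{Prop:Compare}
\begin{description}
\item[(a)] W.h.p., $\bar M:P\geq4\gamma_\epsilon$ on $\frac13\BB$ for all $P\in\mathcal P$. Consequently, on $\frac13\BB$, the field $Y=\bar M/\gamma_\epsilon-I$ satisfies $\tr Y\geq cq(Y)$, and
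\begin{equation}
\label{Eq:Lower}
\bar M:(I+X)\geq\gamma_\epsilon\tr(I+X)-C\gamma q(X)\qquad\text{whenever }I+X\geq0.
\end{equation}
\item[(b)] Let $P\in\mathcal P$ and $\chi\in C_c^\infty(\frac13\BB)$ be deterministic, with $\|\chi\|_{C^2}\leq\lambda^A$. Then $-\ip W{\chi y}\approx\int\chi M:H_r$. If $\chi\geq0$, then
\begin{equation}
\label{Eq:Upper}
\int\chi M:H_r-\gamma_\epsilon\int\chi P:H_r\prec\sup_{\rho\leq r}\int\chi^{[\rho]}|\Delta u_{r_2}|+\lambda^{-100}.
\end{equation}
\end{description}
\end{prop}

\begin{proof}
\textbf{(a)} Take $\chi=\phi_{r_1}(x-\cdot)$. By (S2), \eqref{Eq:zSup} and Lemmas~\ref{Lem:Local} and~\ref{Lem:Ref}, the following hold up to errors that are much smaller than $r_1$ when $A_3$ is large:
\[
M_{r_1}(x):P\geq-\int\chi M:D^2z^P=-\ip W{\chi z^P}\geq4\gamma_\epsilon.
\]
A net in $(x,P)$ gives the first claim. The choice $P=I$ shows that $\tr Y\geq0$, so $q(Y)\leq C\{q(Y^\circ)+\tr Y\}$. Then \eqref{Eq:Algebra}, with a small fixed $\theta$, gives $\tr Y\geq cq(Y)$. If $|X|\leq1/4$, then \eqref{Eq:Lower} follows on taking $P=(I+X)/\det(I+X)^{1/4}$ and expanding the determinant. Otherwise its right-hand side is negative.

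\textbf{(b)} By (S2), Lemma~\ref{Lem:Local} and (S1),
\[
\ip W{\chi y}\approx\int\chi M:(H-H_r)\approx-\int\chi M:H_r.
\]
Let $(z,N)=(z^{P^{-1}},N^{P^{-1}})$. By Lemma~\ref{Lem:Ref} and a net, $N_{r_1}\leq(\gamma_\epsilon+r_1)P$ on $\frac13\BB$. Since $H$ and $H_r$ are non-negative definite, (S2) and Lemma~\ref{Lem:Local} for $(z,N)$ give
\[
-\ip{W+\epsilon z}{\chi y}\approx\int\chi N:(H_r-H)\lessapprox\int\chi N_{r_1}:H_r\lessapprox\gamma_\epsilon\int\chi P:H_r.
\]
It remains to bound $\ip{\epsilon z}{\chi y}$. Here we may replace $u$ by $u_{r_2}$ in the definition of $y$, and then apply Lemma~\ref{Lem:Noise}(b) with $R=r$.
\end{proof}

The next result is an energy estimate of Caccioppoli type.

\begin{prop}
\label{Prop:Energy}
Let $\omega$ be a weight with centre in $B(0,\lambda^4)$ and radius $R\in[\lambda^{-1},\lambda]$. Let $b$ be a constant, possibly random, and put $v=u-b$. Suppose that, for some $c_0>0$, w.h.p. $|u|+|b|\leq\lambda^{-c_0}R^2$ and $|\nabla u|\leq\lambda^{-c_0}R$ within distance one of the support of $\omega$. Then, for every $\ell=\lambda^{-A}\leq R$,
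\[
\Bigl(\int\omega uv\Bigr)_++\int\omega\bigl\{q(D^2u_\ell)+q(M_\ell/\gamma-I)\bigr\}\prec\cY\equiv R^{-4}\int\omega v^2+\frac{R^4}{\gamma^2}+\Bigl(\int\omega uv\Bigr)_-.
\]
\end{prop}

\begin{proof}
By Jensen's inequality, it suffices to treat large $A$. Choose the scales \eqref{Eq:Scales} so that Proposition~\ref{Prop:Compare} applies to translates of $\phi_\ell$. Since $\cY\geq\lambda^{-7}$, the errors denoted by $\approx$ may be ignored, even after integration against $\omega$. Fix a small $\kappa>0$, and put
\[
\theta=\lambda^{-\kappa},\qquad\cE(\ell)=\int\omega q(D^2u_\ell),\qquad\cE^\circ(\ell)=\int\omega q\bigl((D^2u_\ell)^\circ\bigr).
\]
By Jensen's inequality again, $\cE(\ell)+\cE(r)\lessapprox C\cE(r_2)$.

Apply (S2) to $\omega v_r$, and subtract $\gamma_\epsilon\int\Delta(\omega v_r)=0$. After rearranging,
\begin{multline}
\label{Eq:Identity}
\gamma\int\omega uv+\gamma_\epsilon\int\omega\tr Y+\int\omega(\gamma_\epsilon\tr H_r-M:H_r)\\
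\approx-\ip W{\omega v_r}+\gamma_\epsilon\int Y:[\omega,v_r].
\end{multline}
The second term on the left is at least $c\gamma_\epsilon\int\omega q(Y)$.

For the third term, use \eqref{Eq:Upper} with $\chi=\phi_\ell(x-\cdot)$. By a net in $(x,P)$, uniformly in $x$,
\[
(M:H_r)_\ell(x)-\gamma_\epsilon\min_{P\in\mathcal P}P:\{I+D^2u_\ell(x)\}\prec\ell^{-4}\int_{B(x,3\ell)}|\Delta u_{r_2}|+\lambda^{-100}.
\]
Integrate this against $\omega$ and apply \eqref{Eq:Algebra}. Since $A$ is large, the first bound of Lemma~\ref{Lem:Local} lets us replace $\omega_\ell$ by $\omega$. We conclude that the third term in \eqref{Eq:Identity} is at least $\gamma_\epsilon\{\theta\cE^\circ(\ell)-C\theta^2\cE(\ell)\}$, up to an error $\prec\int\omega|\Delta u_{r_2}|$.

By Lemma~\ref{Lem:Noise}(b), $|\ip W{\omega v_r}|\prec R^{-2}\int\omega|v|+\int\omega|\Delta u_r|$. After division by $\gamma$, this bound and the preceding error are at most
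\[
C\cY+C\gamma^{-1}\bigl\{R^2\cE(r_2)^{1/2}+\cE(r_2)\bigr\}\leq C\theta^2\cE(r_2)+C\theta^{-2}\cY.
\]

For the last term in \eqref{Eq:Identity}, we have $|[\omega,v_r]|\leq C\omega a$, where $a=|\nabla v_r|/R+|v_r|/R^2\leq2\lambda^{-c_0}$. Because $a$ is small, $Ca|Y|\leq\frac c2q(Y)+C'a^2$. Integration by parts gives
\[
\int\omega a^2\leq CR^{-2}\int\omega|v_r||\Delta u_r|+CR^{-4}\int\omega v_r^2\leq C\theta^2\cE(r)+C\theta^{-2}\cY.
\]
In the last step we used Young's inequality where $|\Delta u_r|\leq1$, and $|v_r|\leq\theta^2R^2$ elsewhere. Collecting terms,
\begin{equation}
\label{Eq:Step}
\Bigl(\int\omega uv\Bigr)_++\int\omega q(Y)+\theta\cE^\circ(\ell)\prec\theta^2\cE(r_2)+\theta^{-2}\cY.
\end{equation}

We next recover the trace of the Hessian from its traceless part. For $f=v_\ell$, \eqref{Eq:Dyadic} gives
\[
\Delta(f_\rho-f_{2\rho})=K_\rho*\Delta^2f=\frac43\sum_{i,j}\partial_i\partial_jK_\rho*(D^2f)^\circ_{ij},
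\]
and $\|D^2K_\rho\|_1=C$. Up to an error that may be ignored, $\Delta f$ is the sum of $\Delta f_R$ and $O(\log\lambda)$ such terms. Jensen's inequality yields $\cE(\ell)\prec\cE^\circ(\ell)+\cY$. Thus \eqref{Eq:Step} implies that w.h.p.
\[
\cE(\ell)\leq\theta^{1/2}\cE(r_2)+\theta^{-4}\cY.
\]
Now repeat the argument with $r_2$ in place of $\ell$, and so on. At every scale $\cE\leq\lambda^C$, by (S1) and (S3). After a number of repetitions that depends only on $\kappa$ and $C$, we obtain $\cE(\ell)\leq C\theta^{-4}\cY$ w.h.p. As $\kappa$ is arbitrary, $\cE(\ell)\prec\cY$.

The other two bounds follow by substituting this bound, at scale $r_2$, into \eqref{Eq:Step}. To pass from $Y$ to $M_\ell/\gamma-I$, use Lemma~\ref{Lem:Noise}(c) and Jensen's inequality.
\end{proof}

\begin{cor}
\label{Cor:Apriori}
For each $\ell=\lambda^{-A}$, uniformly in $|x|\leq\lambda^3$, we have $|u(x)|\prec\gamma^{-1/2}$, $|\nabla u(x)|\prec\gamma^{-1/4}$ and
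\[
\int_{B(x,1)}\bigl\{u^2+|\nabla u|^2+q(D^2u_\ell)+q(M_\ell/\gamma-I)\bigr\}\prec\gamma^{-2}.
\]
In particular, if $\chi$ is supported in $B(0,C)$ and $\|\chi\|_{C^1}\leq C$, then
\begin{equation}
\label{Eq:Flux}
\Bigl|\int\chi\,dM-\gamma I\int\chi\Bigr|\prec1.
\end{equation}
\end{cor}

\begin{proof}
When $b=0$ and $R$ is a positive power of $\lambda$, the first term of $\cY$ can be absorbed into the left-hand side of Proposition~\ref{Prop:Energy}. By Lemma~\ref{Lem:Crude}, we may take $R=\lambda^{1/6}$. This gives $\int\omega u^2\prec R^4\gamma^{-2}\leq C\lambda^{-1/3}$, so $|u|+|\nabla u|\leq C$ on $B(0,\lambda^4)$ by (F1).

We may now take $R=\lambda^\kappa$ for any small $\kappa>0$. This gives the integral bound, apart from its gradient term, and (F1) gives the pointwise bounds. For the gradient term, let $\chi\geq0$ be a cut-off and use
\[
\int\chi|\nabla f|^2\leq\int\chi|f||\Delta f|+\tfrac12\int f^2|\Delta\chi|.
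\]
For $f=u_\ell$, the right-hand side is $\prec\gamma^{-2}$ by \eqref{Eq:Huber}. For $f=u-u_\ell$, it is at most $\lambda^C\ell$, and we may take $A$ large. Finally, \eqref{Eq:Flux} follows from \eqref{Eq:Huber}, again with $A$ large.
\end{proof}

\subsection{Linearisation}

We now prove the weak form of \eqref{Eq:PDE}.

\begin{prop}
\label{Prop:Linear}
Let $w$ be a smooth deterministic function, supported in a unit ball with centre in $B(0,\lambda^2)$, with $\|w\|_{C^3}\leq1$. In both models,
\[
\Bigl|\ip Ww+\gamma\int u\,\bigl(w+\tfrac34\Delta^2w\bigr)\Bigr|\prec\gamma^{-1/112}.
\]
\end{prop}

\begin{proof}
Put
\[
\ell=\gamma^{-1/56},\qquad s=\ell^3,\qquad t=\ell^{1/2}/\gamma,
\]
and choose the scales \eqref{Eq:Scales} with $A=10$. Call a term \emph{small} if its absolute value is $\prec\ell/\gamma=\gamma t^2$. We write $\simeq$ and $\gtrsim$ for relations that hold up to small terms. By Corollary~\ref{Cor:Apriori}, \eqref{Eq:Huber} and Lemma~\ref{Lem:Noise}(c), simultaneously for all $F$ supported within a bounded distance of the support of $w$,
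\begin{equation}
\label{Eq:Pair}
\int|F|\bigl(\gamma|u_r|+\gamma|D^2u_r|+\gamma|D^2u_{r_2}|+|\bar M-\gamma_\epsilon I|\bigr)\prec\|F\|_2+\gamma^{-1}\|F\|_\infty.
\end{equation}

\emph{Step 1: a second sample.} Take a grid of cubes of side $\ell$. Let $Q_0$ be a cube of side between 4 and 5 that is a union of grid cubes and contains the support of $w$. Below, $Q$ ranges over the grid cubes in $Q_0$, and $x_Q$ is the centre of $Q$.

Choose cut-offs with values in $[0,1]$ and $k$th derivatives $O(s^{-k})$, as follows. The function $\chi_Q$ is supported in the set $Q^-$ of points of $Q$ at distance at least $s$ from $\partial Q$, and equals one at distance at least $2s$. The function $\chi_0$ equals one on $Q_0$ and is supported within distance $s$ of it. Then $\zeta=\chi_0-\sum_Q\chi_Q$ is non-negative and supported within distance $2s$ of the grid hyperplanes, so $\|\zeta\|_2\leq C\ell$.

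We carry out the argument simultaneously for the $\lfloor\ell^{-2}\rfloor$ deterministic grids obtained by shifting a fixed grid through successive multiples of $(s,s,s,s)$. Each point lies in the support of $\zeta$ for at most $C$ of them. By Corollary~\ref{Cor:Apriori}, at least one of these grids satisfies
\begin{equation}
\label{Eq:Layer}
\gamma\int\zeta\,q(D^2u_r)\prec\ell^2/\gamma,
\end{equation}
and the conclusion will be read off from that grid.

Define
\[
S_Q=tD^2w(x_Q),\qquad a_Q=\det(I+S_Q)^{1/4},\qquad T_Qx=x_Q+a_Q^{-1/2}(I+S_Q)^{1/2}(x-x_Q).
\]
The map $T_Q$ preserves volume, and $T_Q(Q^-)\subseteq Q$ because $t\ell=o(s)$. In each $Q$, move the points of $\Pi$ that lie in $T_Q(Q^-)$ by $T_Q^{-1}$. Redistribute the other points of $\Pi\cap Q$ independently and uniformly on $Q\setminus Q^-$. In Model 1, do this to the underlying sequence of uniform points, so that the sample changes too.

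This operation preserves the law of the data and the number of points in each cube. We denote objects built from the new data by primes. All earlier results, including \eqref{Eq:Lower} and \eqref{Eq:Pair}, apply to them. With $\tilde\chi_Q=\chi_Q\circ T_Q^{-1}$, we have
\begin{equation}
\label{Eq:Transport}
\ip{W'}{\chi_Q\,(u\circ T_Q)}=\ip W{\tilde\chi_Qu}.
\end{equation}

\emph{Step 2: $V'-V$ is small.} Describe each competitor in the maximisation of $J$ by a function $v$. In Model 1, $v=h^{-2}(\psi-\psi_0)(h\,\cdot)$, and in Model 2, $v$ is the competitor itself. In both cases a data point at $x$ contributes $-m^{-1/2}v(x)$ to $J$.

Fix $\kappa>0$. Let $Z$ be the supremum of $J$ over those competitors that are 1-Lipschitz on $Q_0$ and satisfy $\|\nabla v\|_{L^2(Q_0)}\leq\lambda^\kappa/\gamma$. By Corollary~\ref{Cor:Apriori}, $Z=V$ and $Z'=V'$ w.h.p.

Condition on everything except the positions of the uniform points within their cubes $Q$. Then $Z$ and $Z'$ have the same conditional law. Let $v$ attain the supremum, or approach it. Moving a point from $x$ to $x'$ lowers $Z$ by at most $m^{-1/2}|v(x)-v(x')|$. By (F4) and the Poincar\'e inequality, up to a term that is negligible in every $L^p$,
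\[
\mathcal V\leq\sum_Q\frac1{|Q|}\int_Q\int_Q\{v(x)-v(x')\}^2\,dx\,dx'\leq C\ell^2\lambda^{2\kappa}\gamma^{-2}.
\]
So (F3) shows that $V'-V$ is small.

\emph{Step 3: a test function for the second sample.} Put $F_Q=a_Qu_r\circ T_Q-u_r$ and
\begin{align*}
g&=tw-\chi_0u+\zeta u_r+\sum_Qa_Q\chi_Q\,(u\circ T_Q)\\
&=tw-\chi_0y+\sum_Q\chi_Q(a_Qy\circ T_Q+F_Q).
\end{align*}
We evaluate $J'$ at the old maximiser plus $g$. This function need not satisfy the convexity constraint, but the concave functional $J'$ still lies below its tangent at the new maximiser. In Model 1 the two maximisers have the same domain, since by Lemma~\ref{Lem:Crude} the moved points are interior to the convex hull both before and after the move. The value of $J'$ at our function is therefore at most
\[
V'-\ip{\Lambda'}{u+g-u'}\lessapprox V'-\int M':(D^2g+\chi_0H).
\]
Here we used that $\int M':H'$ is negligible and that $(1-\chi_0)M':H\geq0$.

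We compare this value with $V$. In Model 1 we expand the exponential in $J$ to second order, with negligible error, using $mh^4=\gamma^2$ and the bound on $W_n-W$ from Lemma~\ref{Lem:Crude}. In both models we obtain
\begin{equation}
\label{Eq:Master}
V'-V\gtrsim\mathrm I+\mathrm{II}-\frac\gamma2\int(2ug+g^2),
\end{equation}
where
\[
\mathrm I=\ip W{\chi_0u}-\ip{W'}{\chi_0u+g},\qquad\mathrm{II}=\int M':(D^2g+\chi_0H).
\]

On the doubled cubes $2Q$, Corollary~\ref{Cor:Apriori} gives $|F_Q|\prec t\gamma^{-1/4}\leq\gamma^{-5/4}$ and $|\nabla F_Q|\prec\gamma^{-1/4}$. By \eqref{Eq:Pair}, $\sum_Q\int_{2Q}|\Delta F_Q|\prec\gamma^{-1}$. Integration by parts now yields
\begin{equation}
\label{Eq:GradF}
\sum_Q\int_Q|\nabla F_Q|^2\leq C\sum_Q\int_{2Q}\bigl(|F_Q||\Delta F_Q|+\ell^{-2}F_Q^2\bigr)\prec\gamma^{-9/4}.
\end{equation}
Also $|g-tw|\prec\gamma^{-5/4}$, so
\begin{equation}
\label{Eq:Mass}
\frac\gamma2\int(2ug+g^2)\simeq t\gamma\int uw.
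\end{equation}

\emph{Step 4: the term} II. Let $H_Q=(I+S_Q)^{1/2}(H_r\circ T_Q)(I+S_Q)^{1/2}$. Then
\[
D^2(a_Qy\circ T_Q)\geq-H_Q,\qquad D^2F_Q=H_Q-H_r-S_Q.
\]
By Lemma~\ref{Lem:Local}, we may discard the terms $[\chi_0,y]$ and $[\chi_Q,a_Qy\circ T_Q]$ in $D^2g$. Hence
\[
\mathrm{II}\gtrsim\int\bar M':(\zeta H_r+\Theta),\qquad\Theta=tD^2w-\sum_Q\chi_QS_Q+\sum_Q[\chi_Q,F_Q].
\]
The field $tD^2w-\sum_Q\chi_QS_Q$ has $L^2$ norm $O(t\ell)$ and supremum norm $O(t)$. By \eqref{Eq:GradF} and the bounds preceding it, the rest of $\Theta$ has $L^2$ norm $\prec s^{-2}\gamma^{-9/8}=\ell/\gamma$ and supremum norm $\prec s^{-2}\gamma^{-1/4}\leq\ell$. By \eqref{Eq:Pair}, therefore, $\int\bar M':\Theta\simeq\gamma_\epsilon\int\tr\Theta$. By \eqref{Eq:Lower} and \eqref{Eq:Layer}, $\int\zeta\bar M':H_r\gtrsim\gamma_\epsilon\int\zeta\tr H_r$. Moreover,
\[
\int\tr\Theta=-\sum_Q\int\chi_Q(\tr S_Q+\Delta F_Q)=\sum_Q\int\chi_Q(\tr H_r-\tr H_Q).
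\]
Changing variables by $T_Q$, we conclude that
\begin{equation}
\label{Eq:II}
\mathrm{II}\gtrsim\gamma_\epsilon\int\chi_0\tr H_r-\gamma_\epsilon\sum_Q\int\tilde\chi_Q(I+S_Q):H_r.
\end{equation}

\emph{Step 5: the term} I. Put $\tilde\zeta=\chi_0-\sum_Qa_Q\tilde\chi_Q$, so that $\|\tilde\zeta\|_2\leq C\ell$ and $\|\tilde\zeta\|_\infty\leq C$. By \eqref{Eq:Transport},
\[
\mathrm I=-t\ip{W'}w-\ip{W'}{\zeta u_r}+\ip W{\tilde\zeta u_r}+\ip W{\tilde\zeta y}.
\]
The counts in each cube agree, so in $\ip{W'-W}w$ we may subtract from $w$ its averages over the cubes. Lemma~\ref{Lem:Noise}(a) then gives $|\ip{W'-W}w|\prec\ell$. The second and third terms are small, by Lemma~\ref{Lem:Noise}(b) with $R=1$ and \eqref{Eq:Pair}. The fourth is $\simeq-\int\tilde\zeta M:H_r$, by Proposition~\ref{Prop:Compare}(b).

Write $\tilde\zeta=\chi-Ct\chi_0$, with $C$ so large that $\chi\geq0$, and note that $\|\chi\|_2\leq C\ell$. By \eqref{Eq:Upper} with $P=I$ and \eqref{Eq:Pair},
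\[
\int\chi(M:H_r-\gamma_\epsilon\tr H_r)\prec\ell/\gamma.
\]
By \eqref{Eq:Lower} and Corollary~\ref{Cor:Apriori}, $-t\int\chi_0(M:H_r-\gamma_\epsilon\tr H_r)\prec t/\gamma$. Therefore
\begin{equation}
\label{Eq:I}
\mathrm I\gtrsim-t\ip Ww-\gamma_\epsilon\int\chi_0\tr H_r+\gamma_\epsilon\sum_Qa_Q\int\tilde\chi_Q\tr H_r.
\end{equation}

\emph{Step 6: conclusion.} Since $a_Q=1+\frac14\tr S_Q+O(t^2)$, we have $I+S_Q-a_QI=S_Q^\circ+O(t^2)$. Add \eqref{Eq:II} and \eqref{Eq:I}. The terms of order $\gamma$ cancel, and \eqref{Eq:Pair} and Lemma~\ref{Lem:Noise}(c) give
\[
\mathrm I+\mathrm{II}+t\ip Ww\gtrsim-\gamma_\epsilon\sum_Q\int\tilde\chi_QS_Q^\circ:D^2u_r\simeq-t\gamma\int(D^2w)^\circ:D^2u_r\simeq-\frac34t\gamma\int u\,\Delta^2w.
\]
In the last step we moved the mollifier onto $w$, removed it using the bound on $\|w\|_{C^3}$, and integrated by parts. With Step 2, \eqref{Eq:Master} and \eqref{Eq:Mass}, this shows that
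\[
-t\Bigl\{\ip Ww+\gamma\int u\bigl(w+\tfrac34\Delta^2w\bigr)\Bigr\}\prec\ell/\gamma=t\gamma^{-1/112}.
\]
The same argument with $-w$ in place of $w$ completes the proof.
\end{proof}

\begin{prop}
\label{Prop:Point}
In both models, $|\gamma u(0)+\ip WG|\prec\gamma^{-c}$.
\end{prop}

\begin{proof}
Put $\rho=\gamma^{-1/896}$ and let $|x|\leq\lambda$. Truncate $G_\rho(x-\cdot)$ smoothly at distance $\lambda$ from $x$, which causes a negligible error. Then split it by a partition of unity at unit scale. The $C^3$ norms of the pieces sum to at most $C\rho^{-7}$. Since $(1+\frac34\Delta^2)G_\rho=\phi_\rho$, Proposition~\ref{Prop:Linear} and a net give
\begin{equation}
\label{Eq:Smoothed}
\sup_{|x|\leq\lambda}|\gamma u_\rho(x)+(G_\rho*W)(x)|\prec\gamma^{-1/112}\rho^{-7}=\rho.
\end{equation}

It remains to exclude a spike of $u$ at the origin. Put $R=\rho^{1/3}$ and $v=u-u_\rho(0)$, and let $\omega$ be the weight of radius $R$ centred at the origin. As $\nabla G\in L^2$, we have $|\nabla G_\rho*W|\prec1$ on $B(0,\lambda)$. Thus \eqref{Eq:Smoothed} gives $\gamma|u_\rho(x)-u_\rho(0)|\prec\rho+|x|$ there. Also, $\int\omega(u-u_\rho)^2\prec\rho^2\gamma^{-2}$, by the gradient bound in Corollary~\ref{Cor:Apriori}. Therefore
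\[
\int\omega v^2\prec R^6\gamma^{-2},\qquad\Bigl|\int\omega uv\Bigr|\prec R^3\gamma^{-2}.
\]
By Corollary~\ref{Cor:Apriori}, the hypothesis of Proposition~\ref{Prop:Energy} holds with $b=u_\rho(0)$. With $f=u*\phi_{\lambda^{-100}}$, that proposition gives
\[
\int_{B(0,R)}q(D^2f)\prec R^2\gamma^{-2}.
\]

Choose $\rho_*=2^{-k}\rho$ within a factor of two of $(R/\gamma)^{1/2}$. For $\rho'=2^{-j}\rho$ with $1\leq j\leq k$, \eqref{Eq:Dyadic} and \eqref{Eq:Huber} give
\[
|f_{\rho'}(0)-f_{2\rho'}(0)|\prec\rho_*^2+\rho_*^4/\rho'^2\leq2\rho_*^2.
\]
If $\Phi$ is convex, then so is $\rho'\mapsto\Phi_{\rho'}(0)$, and hence $0\leq\Phi_{\rho_*}(0)-\Phi(0)\leq\Phi_{2\rho_*}(0)-\Phi_{\rho_*}(0)$. Applied to $\Phi=f+|x|^2/2$, this shows that $|f(0)-f_{\rho_*}(0)|\prec\rho_*^2$. Summing over the $O(\log\lambda)$ scales, we obtain $|u(0)-u_\rho(0)|\prec R/\gamma$.

Finally, $\|G-G_\rho\|_2\leq C\rho$, and $G$ belongs to $L^p$ for every finite $p$. Rosenthal's inequality therefore gives $|\ip W{G-G_\rho}|\prec\rho$. The result follows from \eqref{Eq:Smoothed}.
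\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{Thm:Stiff}]
Consider Model 2. By Proposition~\ref{Prop:Point}, and by \eqref{Eq:Flux} applied around each point of the torus,
\[
\gamma^2\,\E u(0)^2\to\sigma^2,\qquad L'^{-4}\,\E\tr M(\T)=4\gamma\{1+o(1)\},
\]
uniformly in $L'$. The exceptional events do not affect these expectations. Indeed, by Lemma~\ref{Lem:Crude}, the local quantities involved are at most $\lambda^C$ outside an event of probability $e^{-c\lambda^2}$, and by Lemma~\ref{Lem:Dual} their $L^4$ norms are at most $\nu^C$. It follows that $E(m,L',\gamma)=4\gamma\{1+o(1)\}$.

Now take $\nu_0$ large, and put $F(\nu)=E(\nu_0^3,1,\nu_0^3/\nu)$ for $\nu\in[\nu_0,\nu_0^2]$. By \eqref{Eq:Scaling}, $F(\nu)=E(m,L',\gamma)$ with $L'=(\nu_0^3/m)^{1/4}\in[\nu^{1/10},\nu]$. The quantity $\epsilon\E z(0)^2$ is invariant under this scaling. Hence, uniformly over this range of $\nu$,
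\[
F(\nu)=4\gamma\{1+o(1)\},\qquad\nu F'(\nu)=\frac\gamma2\E u(0)^2=\frac{\sigma^2}{2\gamma}\{1+o(1)\}.
\]
So $\nu(F^2)'=4\sigma^2\{1+o(1)\}$. Integrating from $\nu_0$ to $\nu_0^2$, and writing $\beta(\nu)=\gamma(\nu)^2/\log\nu$, we find
\[
\beta(\nu_0^2)=\{1+o(1)\}\Bigl\{\frac{\beta(\nu_0)}2+\frac{\sigma^2}8\Bigr\}.
\]
By Lemma~\ref{Lem:Dual}, $\beta$ is locally bounded for large arguments, so this recursion shows that it is bounded. Taking upper and lower limits gives $\beta\to\sigma^2/4=1/(96\pi^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
\textbf{(a)} We work in Model 1, noting that $\bar f_n$ is also affine equivariant. By Theorem~\ref{Thm:Stiff}, $\gamma^2\sim(\log n)/(192\pi^2)$. Thus $B_n(0)=h\{1+o(1)\}I$, and $m$ is of order $(n\log n)^{1/2}$.

Up to a negligible error, $\hat f_n(0)=f_0(0)e^{-h^2u(0)}$. Also $h^2/\gamma=m^{-1/2}$, and the coupling gives $\ip{W_n-W}G=o_p(1)$. Proposition~\ref{Prop:Point} therefore yields
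\begin{align*}
\hat f_n(0)-f_0(0)&=f_0(0)m^{-1/2}\{\ip{W_n}G+o_p(1)\}\\
&=\frac1{nh^4}\sum_{i=1}^n\{G(X_i/h)-\E G(X_i/h)\}+o_p(m^{-1/2}).
\end{align*}
Dilation is continuous in $L^2$, so we may replace $hI$ by $B_n(0)$ in the centred sum. Since the first and second moments of $G$ vanish, $\E\bar f_n(0)-f_0(0)=O(h^{2+c})=o(m^{-1/2})$. This proves (a) at a single point. All constants in the argument can be chosen uniformly over a compact set of regular points.

\textbf{(b)} The variance of $\bar f_n(x)$ is asymptotic to
\[
\frac{f_0(x)\sigma^2}{n\det B_n(x)}=\frac{\tau^2(x)}{(n\log n)^{1/2}}.
\]
Covariances between distinct points are of smaller order, because $G$ decays exponentially. Since $G\in L^3$ and $n\det B_n(x)\to\infty$, Lyapunov's central limit theorem applies. The claim follows from (a) and the bound on the bias.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:CI}]
By the uniformity in Theorem~\ref{Thm:Main}(a), $\hat\psi_n-\psi_0=o_p(n^{-1/4})$ at each of the finitely many points used in $\hat\cH(x)$. Hence $\hat\cH(x)\stackrel{p}{\to}\cH(x)$ and $\hat\tau(x)\stackrel{p}{\to}\tau(x)$. Now apply Theorem~\ref{Thm:Main}(b) and Slutsky's theorem.
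\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Smooth}]
By the properties in Section~\ref{Sec:Def} and the non-negativity of the Kullback--Leibler divergence,
\[
a\int|x|^2\,d(\PP_n-\hat P_n)\leq\int(\psi_0-\hat\psi_n)\,d(\PP_n-\hat P_n)\leq\int\log(\hat f_n/f_0)\,d\PP_n.
\]
With $g_n=\max(\hat f_n,1/n)$, the right-hand side is at most
\[
\int\log g_n\,d(\PP_n-P_0)+\int\psi_0\,d(\PP_n-P_0)+\int f_0\log(g_n/f_0).
\]
The upper level sets of $g_n$ are convex, and $\sup\hat f_n=O_p(1)$ \citep{CuleS2010}. The supremum of $|\PP_n-P_0|$ over convex sets has expectation $O(n^{-2/5})$ \citep[Corollary~1]{KDR2019}. So the first term is $O_p(n^{-2/5}\log n)$. The second is $O_p(n^{-1/2})$. The third is at most $O_p(n^{-1}\log^4n)$, as we see by using $\log t\leq t-1$ on $B(0,\log n)$ and the Gaussian tail bound for $f_0$ outside it. Hence $\tr\hat A=O_p(n^{-2/5}\log n)$.

By Lemma~\ref{Lem:Crude}, with probability tending to one, $\hat f_n/f_0$ is bounded and $O(n^{-1/8}\log n)$-Lipschitz on a fixed neighbourhood of $x$. We expand $f_0$ to second order on this neighbourhood, and apply Markov's inequality to the mass that the smoothing kernel places outside it. This gives
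\[
\tilde f_n(x)-\hat f_n(x)=O_p\bigl\{\tr\hat A+n^{-1/8}(\log n)(\tr\hat A)^{1/2}\bigr\}=o_p\{(n\log n)^{-1/4}\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Bias}]
Let $\mathcal K\subseteq\mathcal R$ be a compact neighbourhood of the support of $F$. Put $\rho_n=(n^{-1}\log n)^{1/8}$ and $\mathsf m_n=(n/\log n)^{1/2}\,\mathsf M_n*\phi_{\rho_n}$.

In the coordinates of Model 1, $\mathsf M_n$ is $m^{1/2}h^2/n$ times the image of $M$ under $x\mapsto hx$. Since $\rho_n/h$ is bounded above and below, \eqref{Eq:Flux} gives w.h.p.
\[
(\mathsf M_n*\phi_{\rho_n})(0)=\frac{\gamma\nu}n\{I+o(1)\}=\frac{f_0(0)^{1/2}}{8\sqrt3\,\pi}\Bigl(\frac{\log n}n\Bigr)^{1/2}\{I+o(1)\}.
\]
Undoing the affine normalisation, we find that for each $x\in\mathcal K$, w.h.p. $\mathsf m_n(x)=\mathsf m(x)+o(1)$. The error and the failure probability are uniform in $x$.

By Lemma~\ref{Lem:Crude} and a finite cover, $\sup_{\mathcal K}|\mathsf m_n|\leq\log^Cn$ on an event $\Omega_n$ whose probability tends to one. Fubini's theorem gives $\E(1_{\Omega_n}\int_{\mathcal K}|\mathsf m_n-\mathsf m|)\to0$. The first claim follows from the uniform continuity of $F$. The second follows from \eqref{Eq:Mn}, because $\int g\,d(\PP_n-P_0)=O_p(n^{-1/2})$.
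\end{proof}

\end{document}
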